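\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm,bbm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.41cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exx}[theo]{Example}
\newenvironment{ex}{\pushQED{\qed}\exx}{\popQED\endexx}
\newtheorem{remm}[theo]{Remark}
\newenvironment{rem}{\pushQED{\qed}\remm}{\popQED\endremm}
\numberwithin{equation}{section}

\def\bbK{\mathbb{K}}
\def\bbC{\mathbb{C}}
\def\oone{\mathbbm{1}}
\def\Q{\mathcal{Q}}
\def\Sy{\mathcal{S}}
\def\D{\mathcal{D}}
\def\I{\mathcal{I}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fc{\mathfrak{c}}
\def\fb{\mathfrak{b}}
\def\fu{\mathfrak{u}}
\def\ad{\operatorname{ad}}
\def\Sym{\operatorname{Sym}}
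\def\sym{\operatorname{sym}}
\def\Frac{\operatorname{Frac}}
\def\Aut{\operatorname{Aut}}
\def\Fr{\mathrm{Fr}}
\newcommand\ovr[1]{\overline{#1}}
\def\sk{\vspace{2mm}}

\title{Unital Lie algebras and the polynomial conjecture\\ for nilpotent homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that the center of the algebra of invariant differential operators on a homogeneous line bundle over a nilpotent homogeneous space is canonically isomorphic to the Poisson center of the corresponding algebra of invariant polynomials. This answers a question of Duflo for all nilpotent Lie algebras, and it contains the polynomial conjecture of Corwin and Greenleaf as the case of finite multiplicities. We work with the description of linear quantization as the enveloping algebra functor for unital Lie algebras [arXiv:1809.05319], which we use over function fields and over fields of positive characteristic. The isomorphism is characterized by a formula for $p$-th powers, and this formula excludes poles on both sides.
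\end{abstract}

\paragraph*{Keywords:} invariant differential operators, nilpotent Lie algebras, unital Lie algebras, quantization, Hamiltonian reduction, orbit method, reduction modulo $p$

\paragraph*{MSC 2020:} 17B35, 22E25, 22E27, 16S32, 53D20

\tableofcontents


\section{\label{sec:intro}Introduction and summary}
Let $\fg$ be a finite-dimensional Lie algebra over a field of characteristic zero, $\fh\subseteq\fg$ a subalgebra and $\lambda$ a character of $\fh$. Writing $\fh_\lambda:=\{a-\lambda(a):a\in\fh\}$, these data determine an associative algebra and a Poisson algebra,
\begin{flalign}\label{eqn:intro}
\D\,:=\,\big(U(\fg)/U(\fg)\,\fh_\lambda\big)^{\fh}\quad,\qquad
\I\,:=\,\big(\Sym(\fg)/\Sym(\fg)\,\fh_\lambda\big)^{\fh}\quad.
\end{flalign}
The first consists of the invariant differential operators on a line bundle over $G/H$. The second consists of the $H$-invariant polynomials on the affine space of linear forms on $\fg$ that extend $\lambda$. In physical terms, they are the quantum and the classical gauge invariant observables of a system with first class constraints $\fh_\lambda$. Duflo asked in 1986 whether the center of $\D$ is isomorphic to the Poisson center of $\I$ \cite{Duflo86}. (In general one shifts $\lambda$ by a half-density character, which is zero for nilpotent $\fg$.) For $\fh=0$ this is the Duflo isomorphism \cite{Duflo77}. Results for reductive groups, Riemannian homogeneous spaces and symmetric pairs can be found in \cite{Knop}, \cite{Rybnikov} and \cite{CattaneoTorossian}, respectively.
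\sk

For nilpotent groups the problem has been studied mainly through harmonic analysis. Corwin and Greenleaf \cite{CorwinGreenleaf} showed that $\D$ is commutative if the representation induced from a unitary character of $H$ has finite multiplicities, and they related $\D$ in this case to invariant {\em rational} functions. They formulated two conjectures. The first, that commutativity of $\D$ forces finite multiplicities, was proven by Fujiwara, Lion, Magneron and Mehdi \cite{FLMM}. The second, known as the {\em polynomial conjecture}, states that $\D\cong\I$ when the multiplicities are finite. It has been verified under various additional hypotheses, see \cite{Fujiwara} and the monograph \cite{BFLbook}, and its counterpart for restrictions of irreducible representations was proven by Baklouti, Fujiwara and Ludwig \cite{BFLrestriction}. We are not aware of an earlier proof of the polynomial conjecture in general, or of an answer to Duflo's question for arbitrary nilpotent pairs.
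\sk

In this paper we settle both problems. For {\em every} nilpotent $\fg$, every $\fh$ and every $\lambda$, over any field of characteristic zero and without any hypothesis on multiplicities, we construct a canonical isomorphism of algebras
\begin{flalign}
\gamma\,:\,Z(\D)~\stackrel{\cong}{\longrightarrow}~Z(\I)
\end{flalign}
that is compatible with the Duflo isomorphism, see Theorem \ref{theo:main} and Corollary \ref{cor:groups}. Duflo's question for non-nilpotent Lie algebras is not addressed.
\sk

We adopt the language of Bruinsma and Schenkel \cite{BruinsmaSchenkel} from algebraic field theory. They encode the scalars in the canonical commutation relations by the unit of a {\em unital Lie algebra}. Quantization then becomes a left adjoint functor, which is available over very general base categories and can be controlled by its Poincar\'e--Birkhoff--Witt (PBW) filtration. (Over a field, the resulting algebras go back to Sridharan \cite{Sridharan}.) We use the freedom to change the base in two ways. (1)~A linear observable $y$ can be traded for a scalar $t$, by passing from $\bbK$ to $\bbK(t)$ and imposing the constraint $y-t\oone$. This makes an induction possible, but it introduces denominators, and the real difficulty is to show that the quantum and the classical denominators agree. (2)~The same functor can be applied after reduction modulo a large prime $p$. There we show that corresponding observables $P$ and $f$ satisfy $P^p=\Fr(f)$, for a Frobenius map $\Fr$. Since the PBW filtration rules out nilpotent observables, $P$ and $f$ must have the same poles.
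\sk

Two further ingredients are borrowed. The splitting of Heisenberg pairs in our induction is the classical technique of Kirillov and Dixmier, see \cite{Dixmier}. The use of $p$-th powers to pass from quantum to classical objects is known from the work of Tsuchimoto \cite{Tsuchimoto} and of Belov-Kanel and Kontsevich \cite{BKK} on Weyl algebras, from the Frobenius-constant quantizations of Bezrukavnikov and Kaledin \cite{BezrukavnikovKaledin}, and from the work of Tikaradze \cite{Tikaradze} on enveloping algebras.
\sk

The paper is organized as follows. Section \ref{sec:prelim} introduces constrained systems in the language of unital Lie algebras and states the standard results that we rely on. In Section \ref{sec:reductions} we show that every non-trivial nilpotent system admits one of three elementary reductions. Section \ref{sec:Frobenius} defines when a quantum and a classical observable are {\em matched} and proves our key technical result, Proposition \ref{prop:poles}, which says that matched observables have the same poles. In Section \ref{sec:complete} we use this to construct isomorphic maximal commutative subalgebras of $\D$ and $\I$. In Section \ref{sec:centers} we locate the two centers inside these subalgebras and deduce the main theorem. We also show by an example that non-central classical observables need not be symbols of quantum ones. Appendix \ref{app:splitting} contains the proof of the splitting lemma.


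\section{\label{sec:prelim}Preliminaries}
Lie algebras are finite-dimensional unless we say otherwise, and Lie brackets are alternating. The symbol $\bbK$ always denotes a field of characteristic zero. Extension of scalars is indicated by a subscript. In the next two subsections we work over an arbitrary field $k$.

\subsection{Unital Lie algebras and their quantization}
\begin{defi}
A {\em unital Lie algebra} is a Lie algebra $V$ with a distinguished central element $\oone$, which we always assume to be non-zero. Its {\em quantization} and its {\em classical algebra} are
\begin{flalign}
\Q(V)\,:=\,U(V)/(\oone-1)\quad,\qquad \Sy(V)\,:=\,\Sym(V)/(\oone-1)\quad.
\end{flalign}
\end{defi}

The functor $\Q$ is the unital universal enveloping algebra functor of \cite[Section 5]{BruinsmaSchenkel}. It is left adjoint to the functor that regards an associative algebra as a unital Lie algebra. In the same way, $\Sy$ is left adjoint to the forgetful functor from Poisson algebras. Both constructions make sense over commutative rings and commute with change of the base ring.

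\begin{ex}\label{ex:Weyl}
For the Heisenberg Lie algebra of dimension $2m+1$, the quantization is the Weyl algebra $A_m(k)$. We denote its generators by $q_j,\partial_j$ and let it act on $k[q_1,\dots,q_m]$ as usual. For $m=1$ we write the classical algebra as $k[q,r]$ with $\{r,q\}=1$. If we adjoin to a unital Lie algebra $V$ a Heisenberg pair that commutes with $V$, we obtain a unital Lie algebra with quantization $A_1(k)\otimes\Q(V)$ and classical algebra $k[q,r]\otimes\Sy(V)$.
\end{ex}

\subsection{Constrained systems}
\begin{defi}\label{def:system}
A {\em (constrained) system} $X=(V,\fc)$ consists of a unital Lie algebra $V$ and a Lie subalgebra $\fc\subseteq V$ with $\oone\notin\fc$. It is called {\em nilpotent} if $V$ is nilpotent. We set
\begin{flalign}
M_X:=\Q(V)/\Q(V)\,\fc\quad,\qquad N_X:=\Sy(V)/\Sy(V)\,\fc\quad,\qquad
\D_X:=M_X^{\fc}\quad,\qquad \I_X:=N_X^{\fc}\quad,
\end{flalign}
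where $\fc$ acts on $M_X$ by left multiplication and on $N_X$ by Poisson brackets. The elements of $\D_X$ and $\I_X$ are called {\em quantum} and {\em classical observables}.
\end{defi}

Each $P\in\D_X$ defines an endomorphism $[u]\mapsto [u]\,P:=uP$ of the left $\Q(V)$-module $M_X$, and every endomorphism is of this form. Thus $\D_X$ is an algebra, namely the opposite of the endomorphism algebra, and $M_X$ is a right $\D_X$-module. The ring $N_X$ is the coordinate ring of the affine space
\begin{flalign}
\Gamma_X\,:=\,\{\xi\in V^\ast\,:\,\xi(\oone)=1\,,~\xi(\fc)=0\}\quad,
\end{flalign}
and $\I_X$ inherits a Poisson bracket from $\Sy(V)$. We write $Z(\D_X)$ for the center and $Z(\I_X)$ for the Poisson center.

\begin{ex}\label{ex:pair}
Given $(\fg,\fh,\lambda)$, take $V=\fg\oplus k\oone$ and $\fc=\{a-\lambda(a)\oone: a\in\fh\}$. Then $\D_X$ and $\I_X$ are the algebras in \eqref{eqn:intro}.
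\end{ex}

An {\em adapted basis} of $V$ consists of $\oone$, a basis of $\fc$ and further elements $e_1,\dots,e_n$. We write $e^\alpha=e_1^{\alpha_1}\cdots e_n^{\alpha_n}$ for the ordered monomials.

\begin{lem}\label{lem:PBW}
The monomials $e^\alpha$ form a basis of $M_X$ and a basis of $N_X$. If $m\in M_X$ and $P\in\D_X$ are non-zero, then $mP\neq 0$. In particular, $\D_X$ has no zero divisors.
\end{lem}
\begin{proof}
The first statement is the PBW theorem. It shows that the graded module associated to the PBW filtration of $M_X$ is the polynomial ring $\Sym\big(V/(\fc+k\oone)\big)$. Represent $m$ by an element $u\in\Q(V)$ of the same filtration degree. Then the leading term of $mP=uP$ is the product of the leading terms of $m$ and $P$, which is non-zero.
\end{proof}

\subsection{The orbit method}
Let $\Omega$ be an algebraically closed field of characteristic zero, $V$ a nilpotent unital Lie algebra over $\Omega$ and $\xi\in V^\ast$ with $\xi(\oone)=1$. A {\em polarization} of $\xi$ is a subalgebra $\fb\subseteq V$ that is a maximal isotropic subspace for the form $\omega_\xi(v,w):=\xi([v,w])$. Polarizations exist and contain $\oone$. The module induced from the character $\xi\vert_\fb$ is $M_{(V,\fb\cap\ker\xi)}$. The following results are standard, see \cite[Sections 6.1 and 6.2]{Dixmier} for a) and b), \cite{Duflo70} for c) and \cite[Section 4.6]{Dixmier} for d).

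\begin{theo}\label{theo:Dixmier}
\begin{itemize}
\item[a)] The annihilator $J(\xi)\subseteq\Q(V)$ of $M_{(V,\fb\cap\ker\xi)}$ does not depend on the polarization $\fb$.
\item[b)] One has $J(\xi)=J(\xi')$ if and only if $\xi$ and $\xi'$ lie in the same coadjoint orbit.
\item[c)] For every invariant $c\in\Sym(V)^V$, the symmetrization $\sym(c)$ is central and satisfies $\sym(c)-c(\xi)\in J(\xi)$.
\item[d)] For every field $L$ of characteristic zero, $A_m(L)$ is simple with center $L$, and all its $L$-linear derivations are inner.
\end{itemize}
\end{theo}

We also need Rosenlicht's theorem \cite{Rosenlicht}, combined with generic smoothness.

\begin{theo}\label{theo:Rosenlicht}
Let a unipotent algebraic group $G$ act on a geometrically irreducible affine variety $Y$ over $\bbK$. There exist a dense $G$-stable open subset $Y^\circ\subseteq Y$ and a smooth morphism from $Y^\circ$ onto a smooth variety with function field $\bbK(Y)^G$, whose geometric fibers are the $G$-orbits. Moreover, $\bbK(Y)^G=\Frac\big(\bbK[Y]^G\big)$.
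\end{theo}

The last assertion holds because the denominators of an invariant rational function form a non-zero $G$-stable ideal, which contains a non-zero invariant by unipotency.


\section{\label{sec:reductions}Elementary reductions of nilpotent systems}
Our constructions proceed by induction, using the following observation.

\begin{lem}\label{lem:trichotomy}
Let $X=(V,\fc)$ be a nilpotent system over $\bbK$ with $V\neq\bbK\oone$. Then at least one of the following holds:
\begin{itemize}
\item[(I)] There exists $y\in V\setminus(\fc+\bbK\oone)$ with $[\fc,y]\subseteq\fc$.
\item[(II)] There exists a non-zero $z\in\fc$ that is central in $V$.
\item[(III)] There exist $x,y\in V$ with $[V,y]\subseteq\bbK\oone$ and $[x,y]=\oone$, such that $x\in\fc$ or $y\in\fc$.
\end{itemize}
\end{lem}
\begin{proof}
Suppose that (I) and (II) fail. Then the center of $V$ is $\bbK\oone$. By nilpotency there exists $y\notin\bbK\oone$ with $[V,y]\subseteq\bbK\oone$, and $y$ is not central. If $[\fc,y]\neq0$, we can choose $x\in\fc$ with $[x,y]=\oone$. Otherwise $y\in\fc+\bbK\oone$ because (I) fails, and we achieve $y\in\fc$ by subtracting a multiple of $\oone$.
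\end{proof}

In case (II) we set $\ovr X:=(V/\bbK z,\fc/\bbK z)$. The quotient map identifies $M_X$, $N_X$, $\D_X$ and $\I_X$ with the corresponding objects for $\ovr X$. The other two cases require some discussion.

\subsection{\label{subsec:absorb}Absorbing a linear observable into the ground field}
Let $y$ be as in (I). It defines both a quantum and a classical observable. We regard $M_X$ and $N_X$ as $\bbK[t]$-modules, with $t$ acting by (right) multiplication by $y$. Over the field $\bbK(t)$ we define the nilpotent system
\begin{flalign}\label{eqn:Xprime}
X'\,:=\,\big(V_{\bbK(t)}\,,\;\fc_{\bbK(t)}+\bbK(t)\,(y-t\oone)\big)\quad.
\end{flalign}
Let $\D_X^y\subseteq\D_X$ and $\I_X^y\subseteq\I_X$ denote the centralizer and the Poisson centralizer of $y$.

\begin{lem}\label{lem:absorb}
The $\bbK[t]$-modules $M_X$ and $N_X$ are free, and
\begin{subequations}
\begin{flalign}
M_{X'}&=M_X\otimes_{\bbK[t]}\bbK(t)\quad,\qquad N_{X'}=N_X\otimes_{\bbK[t]}\bbK(t)\quad,\\
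\D_{X'}&=\D_X^y\otimes_{\bbK[t]}\bbK(t)\quad,\qquad\;\; \I_{X'}=\I_X^y\otimes_{\bbK[t]}\bbK(t)\quad.
\end{flalign}
\end{subequations}
These identifications respect the module, algebra and Poisson structures. Moreover, $\D_{X'}\cap M_X=\D_X^y$ and $\I_{X'}\cap N_X=\I_X^y$.
\end{lem}
\begin{proof}
Take an adapted basis with $e_n=y$. By Lemma \ref{lem:PBW}, the ordered monomials in $e_1,\dots,e_{n-1}$ form a $\bbK[t]$-basis of $M_X$ and a $\bbK(t)$-basis of $M_{X'}$, and the canonical map $M_X\to M_{X'}$ is $\bbK[t]$-linear. The constraint $y-t\oone$ acts on $m\in M_X$ by $ym-my$. Hence $\D_{X'}\cap M_X=\D_X^y$, and the formula for $\D_{X'}$ follows by clearing denominators. The products agree because a representative in $\Q(V)$ is also a representative in $\Q(V_{\bbK(t)})$. The classical case is identical.
\end{proof}

\subsection{\label{subsec:split}Splitting off a Heisenberg pair}
Let $x,y$ be as in (III). The centralizer $V_0$ of $y$ is an ideal with $V=\bbK x\oplus V_0$. We set $\ovr V:=V_0/\bbK y$, denote by $\ovr\fc\subseteq\ovr V$ the image of $\fc\cap V_0$, and put $\ovr X:=(\ovr V,\ovr\fc)$. For $a\in V_0$ we define the polynomial
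\begin{flalign}\label{eqn:Taylor}
a(q)\,:=\,\sum_{j\geq0}\frac{q^j}{j!}\;\ovr{(\ad x)^j a}\;\in\;\ovr V[q]\quad.
\end{flalign}
The following variant of a classical lemma, see \cite[Section 4.7]{Dixmier}, is proven in Appendix \ref{app:splitting}.

\begin{lem}\label{lem:split}
\begin{itemize}
\item[a)] The assignment $a\mapsto a(q)$, together with $x\mapsto\partial$ or $x\mapsto r$ respectively, defines an algebra isomorphism and a Poisson algebra isomorphism
\begin{flalign}
\Phi:\Q(V)\longrightarrow A_1(\bbK)\otimes\Q(\ovr V)\quad,\qquad
\Phi_0:\Sy(V)\longrightarrow\bbK[q,r]\otimes\Sy(\ovr V)\quad.
\end{flalign}
\item[b)] $\ovr X$ is a nilpotent system. Let $(\ell,\ell_0)=(\partial,r)$ if $x\in\fc$ and $(\ell,\ell_0)=(q,q)$ if $y\in\fc$. Then $\Phi$ and $\Phi_0$ induce isomorphisms
\begin{flalign}
M_X\cong \big(A_1(\bbK)/A_1(\bbK)\,\ell\big)\otimes M_{\ovr X}\quad,\qquad
N_X\cong\big(\bbK[q,r]/(\ell_0)\big)\otimes N_{\ovr X}\quad,
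\end{flalign}
under which $\D_X=1\otimes\D_{\ovr X}$ and $\I_X=1\otimes\I_{\ovr X}$.
\item[c)] Let $\Omega\supseteq\bbK$ be algebraically closed and $\xi\in V_\Omega^\ast$ with $\xi(\oone)=1$. Let $\ovr\xi\in\ovr V_\Omega^{\,\ast}$ be the restriction of the character $\xi\circ\Phi_0^{-1}$ to $\Sy(\ovr V)$. Then $\Phi\big(J(\xi)\big)=A_1(\Omega)\otimes J(\ovr\xi)$.
\end{itemize}
\end{lem}


\section{\label{sec:Frobenius}Comparison through the Frobenius map}
\subsection{Matched observables}
Let $X=(V,\fc)$ be a nilpotent system over a field $\kappa$ of characteristic $p>\dim V$. For $v\in V$ we have $(\ad v)^p=0$ on $V$, so $v^p$ is central in $\Q(V)$. By Jacobson's formula \cite[Chapter V.7]{Jacobson}, the element $(v+w)^p-v^p-w^p$ is a linear combination of brackets of length $p$ in $v$ and $w$, and these vanish. Hence $v\mapsto v^p$ extends to a ring homomorphism $\Fr:\Sy(V)\to\Q(V)$ that raises scalars to the $p$-th power. It maps $\Sy(V)\fc$ into $\Q(V)\fc$ and therefore induces a map
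\begin{flalign}\label{eqn:Frobenius}
\Fr\,:\,N_X~\longrightarrow~M_X~,~~\sum_\alpha c_\alpha\,e^\alpha~\longmapsto~\sum_\alpha c_\alpha^p\,e^{p\alpha}\quad.
\end{flalign}
This map is independent of the adapted basis, and it is injective by Lemma \ref{lem:PBW}.
\sk

Now let $X$ be a nilpotent system over $\bbK$ with a chosen adapted basis, and let $P\in\D_X$ and $f\in\I_X$. A {\em ring of definition} is a finitely generated subring $R\subseteq\bbK$ that contains $1/(\dim V)!$, the structure constants of $V$ and the coefficients of $P$ and $f$. By a {\em reduction} of $R$ we mean a homomorphism $R\to\kappa$ to an algebraically closed field of positive characteristic $p$. The PBW theorem holds over $R$, and $\Q$ and $\Sy$ commute with base change. So every reduction yields a nilpotent system $X_\kappa$ with $p>\dim V$, together with observables $P_\kappa\in\D_{X_\kappa}$ and $f_\kappa\in\I_{X_\kappa}$.

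\begin{defi}\label{def:matched}
We say that $P\in\D_X$ and $f\in\I_X$ are {\em matched} if there exists a ring of definition $R$ such that
\begin{flalign}\label{eqn:matched}
P_\kappa^{\,p}\,=\,\Fr(f_\kappa)
\end{flalign}
holds in $M_{X_\kappa}$ for every reduction $R\to\kappa$.
\end{defi}

\begin{rem}\label{rem:matched}
The condition is preserved when $R$ is enlarged, hence it does not depend on the adapted basis. Reductions always exist, because the residue fields of $R$ at maximal ideals are finite. Since we may adjoin to $R$ the inverse of any non-zero element of $\bbK$, injectivity of \eqref{eqn:Frobenius} shows that $P$ is matched with at most one $f$. Together with Lemma \ref{lem:PBW}, the same argument shows that $P=0$ if and only if $f=0$.
\end{rem}

\subsection{Compatibility with the elementary reductions}
\begin{lem}\label{lem:matchedsplit}
In cases (II) and (III), matched observables of $\ovr X$ are also matched as observables of $X$.
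\end{lem}
\begin{proof}
We choose $R$ so large that all maps involved are defined over it. In case (II), the maps induced by $V\to V/\bbK z$ commute with $\Fr$ after any reduction. In case (III), Example \ref{ex:Weyl} provides a Frobenius map $\kappa[q,r]\otimes\Sy(\ovr V_\kappa)\to A_1(\kappa)\otimes\Q(\ovr V_\kappa)$ that extends the one of $\ovr V_\kappa$. It suffices to verify $\Phi\circ\Fr=\Fr\circ\Phi_0$, which we may do on generators. On $x$ both sides give $\partial^p$. For $a\in (V_0)_\kappa$ write $a(q)=\sum_j q^j a_j$. Brackets of length $p$ vanish in the Lie algebra $\ovr V_\kappa[q]$, so Jacobson's formula gives $\Phi(a^p)=a(q)^p=\sum_j q^{jp}a_j^p=\Fr(\Phi_0(a))$.
\end{proof}

Case (I) is the only one in which denominators appear. They are controlled by the following result.

\begin{propo}\label{prop:poles}
Let $X'$ be the system \eqref{eqn:Xprime} and let $P'\in\D_{X'}$ and $f'\in\I_{X'}$ be matched. Then $P'\in M_X$ if and only if $f'\in N_X$. In this case $P'$ and $f'$ are matched as observables of $X$.
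\end{propo}
\begin{proof}
By Remark \ref{rem:matched} we may assume that $P'$ and $f'$ are non-zero. We use the $\bbK[t]$-bases from the proof of Lemma \ref{lem:absorb}, and we call an element of a free module {\em primitive} if its coefficients generate the unit ideal. We can write
\begin{flalign}
P'\,=\,\frac{a_1}{a_2}\,P\quad,\qquad f'\,=\,\frac{b_1}{b_2}\,f\quad,
\end{flalign}
with monic polynomials $a_1,a_2,b_1,b_2\in\bbK[t]$ and primitive elements $P\in M_X$ and $f\in N_X$. By Lemma \ref{lem:absorb} we have $P\in\D_X^y$ and $f\in\I_X^y$. Primitivity implies that $P'\in M_X$ if and only if $a_1/a_2\in\bbK[t]$, and similarly for $f'$. The first claim thus follows once we show that $a_1b_2=a_2b_1$.
\sk

Every finitely generated subring of $\bbK(t)$ is contained in a ring $R[t,1/h]$, with $R\subseteq\bbK$ finitely generated and $h\in R[t]$ monic. So we may assume that \eqref{eqn:matched} holds for $P'$ and $f'$ and all reductions of such a ring. Enlarging $R$ and $h$, we further arrange that
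\begin{itemize}
\item[(i)] $R$ is a ring of definition for $X$, $P$ and $f$, and both $P$ and $f$ are primitive over $R[t]$,
\item[(ii)] $a_1,a_2,b_1,b_2$ lie in $R[t]$ and divide $h$,
\item[(iii)] every non-zero coefficient of $a_1b_2-a_2b_1$ is invertible in $R$.
\end{itemize}
Fix a reduction $R\to\kappa$. For {\em every} $\tau\in\kappa$ we have the system
\begin{flalign}
X_\tau\,:=\,\big(V_\kappa\,,\;\fc_\kappa+\kappa\,(y-\tau\oone)\big)\quad.
\end{flalign}
In our bases, the quotient maps $M_{X_\kappa}\to M_{X_\tau}$ and $N_{X_\kappa}\to N_{X_\tau}$ are given by setting $t=\tau$. They commute with $\Fr$, and the first one restricts to an algebra homomorphism $\D^y_{X_\kappa}\to\D_{X_\tau}$. We denote the images of $P_\kappa$ and $f_\kappa$ by $P_\tau$ and $f_\tau$.
\sk

If $h(\tau)\neq0$, then $X_\tau$ is obtained from $X'$ by the reduction $R[t,1/h]\to\kappa$ with $t\mapsto\tau$. Our hypothesis then gives $(a_1b_2)(\tau)^p\,P_\tau^{\,p}=(a_2b_1)(\tau)^p\,\Fr(f_\tau)$. This holds for infinitely many $\tau$, hence
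\begin{flalign}\label{eqn:contents}
(a_1b_2)^p\;P_\kappa^{\,p}\,=\,(a_2b_1)^p\;\Fr(f_\kappa)
\end{flalign}
in the free $\kappa[t]$-module $M_{X_\kappa}$.
\sk

Now let $\tau\in\kappa$ be arbitrary, possibly a root of $h$. By (i), both $P_\tau$ and $f_\tau$ are non-zero. Then $P_\tau^{\,p}\neq0$ by Lemma \ref{lem:PBW} applied to $X_\tau$, and $\Fr(f_\tau)\neq0$ by injectivity of \eqref{eqn:Frobenius}. So $P_\kappa^{\,p}$ and $\Fr(f_\kappa)$ are both primitive over $\kappa[t]$. Comparing the monic greatest common divisors of the coefficients in \eqref{eqn:contents}, we find that $a_1b_2=a_2b_1$ in $\kappa[t]$. By (iii) the same holds in $\bbK[t]$, which proves the first claim.
\sk

Finally, suppose that $P'\in M_X$ and $f'\in N_X$. Then we can take $a_2=b_2=1$ above, and \eqref{eqn:contents} becomes $(P'_\kappa)^p=\Fr(f'_\kappa)$. As the reduction $R\to\kappa$ was arbitrary, this proves the second claim.
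\end{proof}


\section{\label{sec:complete}Complete families of commuting observables}
The centers can grow under a reduction of type (I), because $y$ becomes central. We therefore run the induction for maximal commutative subalgebras. For a system $X$ over $\bbK$ we write $E_X:=\Frac(N_X)$. The tautological map $\xi_X:V\to N_X\subseteq E_X$ is the {\em generic point} of $\Gamma_X$.

\begin{propo}\label{prop:complete}
Let $X=(V,\fc)$ be a nilpotent system over $\bbK$. There exist a commutative $\bbK$-algebra $C$ without zero divisors and injective $\bbK$-algebra homomorphisms
\begin{flalign}
i\,:\,C~\longrightarrow~\D_X\quad,\qquad i_0\,:\,C~\longrightarrow~\I_X
\end{flalign}
with the following properties, where $L:=\Frac(C)$ is regarded as a subfield of $E_X$ via $i_0$:
\begin{itemize}
\item[a)] $i(f)$ and $i_0(f)$ are matched for all $f\in C$.
\item[b)] $i(C)$ is its own centralizer in $\D_X$ and $i_0(C)$ is its own Poisson centralizer in $\I_X$.
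\item[c)] $\ad i(f)$ is locally nilpotent on $\D_X$ for all $f\in C$.
\item[d)] There is a surjective $L$-algebra homomorphism $\pi:\Q(V_L)\to A_m(L)$ such that the $\Q(V_L)$-module $M_X\otimes_CL$ is isomorphic to the pullback of $L[q_1,\dots,q_m]$ along $\pi$.
\item[e)] $\ker(\pi)\otimes_L\Omega=J(\xi_X)$ for every algebraically closed field $\Omega\supseteq E_X$.
\end{itemize}
\end{propo}
\begin{proof}
We argue by induction on $\dim V+\dim V/\fc$, for all fields of characteristic zero simultaneously. If $V=\bbK\oone$, take $C=\bbK$ and $m=0$. Otherwise one of the cases of Lemma \ref{lem:trichotomy} applies, and each of them lowers the induction parameter.
\sk

{\em Case (I):} Let $(C',i',i_0',\pi')$ be the data for the system $X'$ over $\bbK(t)$. By Proposition \ref{prop:poles} we can define
\begin{flalign}
C\,:=\,\{f\in C'\,:\,i'(f)\in M_X\}\,=\,\{f\in C'\,:\,i_0'(f)\in N_X\}\quad,
\end{flalign}
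and the restrictions $i$ and $i_0$ of $i'$ and $i_0'$ satisfy a). By Lemma \ref{lem:absorb}, $C$ is a $\bbK[t]$-subalgebra with $C'=C\otimes_{\bbK[t]}\bbK(t)$, and $i$ and $i_0$ take values in $\D_X^y$ and $\I_X^y$. In particular, $\Frac(C)=\Frac(C')$ and $M_X\otimes_CL=M_{X'}\otimes_{C'}L$. We also have $E_X=E_{X'}$ and $\xi_X=\xi_{X'}$. Hence d) and e) hold with $\pi=\pi'$.
\sk

For b), suppose that $P\in\D_X$ commutes with $i(C)$. Then it commutes with $i(t)=y$, so it lies in $\D_{X'}$, where it commutes with $i'(C')$. It follows that $P\in i'(C')\cap M_X=i(C)$. The Poisson case is the same.
\sk

For c), note that $\ad y$ is locally nilpotent on $\Q(V)$ and hence on $\D_X$. Let $P\in\D_X$ satisfy $(\ad y)^{n+1}P=0$. Then $(\ad y)^nP\in\D_X^y\subseteq\D_{X'}$ is annihilated by some power $(\ad i(f))^j$. Since $\ad i(f)$ commutes with $\ad y$, the element $(\ad i(f))^jP$ is annihilated by $(\ad y)^n$. Repeating this $n+1$ times proves c).
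\sk

{\em Case (II):} We use the data for $\ovr X$, precomposing $\pi$ with the quotient map. Property a) follows from Lemma \ref{lem:matchedsplit}, and b), c) and d) are unchanged. The preimage of a polarization of $\xi_{\ovr X}$ is a polarization of $\xi_X$ with the same induced module, which gives e).
\sk

{\em Case (III):} By Lemma \ref{lem:split} b), the data $(C,i,i_0)$ for $\ovr X$ provide data for $X$ that satisfy b) and c). They satisfy a) by Lemma \ref{lem:matchedsplit}. The module $A_1(\bbK)/A_1(\bbK)\ell$ is the pullback of $\bbK[q]$ along an automorphism $\sigma$ of $A_1(\bbK)$, namely the identity if $\ell=\partial$ and the Fourier automorphism if $\ell=q$. So d) holds for $\pi:=(\sigma\otimes\ovr\pi)\circ\Phi$, where $\ovr\pi$ is the homomorphism for $\ovr X$. Finally, the restriction of $\xi_X\circ\Phi_0^{-1}$ to $\Sy(\ovr V)$ is $\xi_{\ovr X}$, so e) follows from Lemma \ref{lem:split} c).
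\end{proof}


\section{\label{sec:centers}The isomorphism of centers}
We fix a nilpotent system $X=(V,\fc)$ over $\bbK$ and data as in Proposition \ref{prop:complete}. We abbreviate $E=E_X$, $\Gamma=\Gamma_X$ and $\xi=\xi_X$, and we choose an algebraic closure $\Omega$ of $E$. By property b), both centers are contained in the images of $C$. We shall describe each of them as the set of elements that are algebraic over a certain subfield of $E$, and then show that the two subfields coincide.

\subsection{The classical center}
Let $G$ be the unipotent group with Lie algebra $V$ and let $Y\subseteq V^\ast$ be the Zariski closure of $G\cdot\Gamma$. An invariant polynomial function on $Y$ that vanishes on $\Gamma$ is zero. Restriction to $\Gamma$ therefore embeds $K_{\mathrm{cl}}:=\bbK(Y)^G=\Frac(\bbK[Y]^G)$ into $E$.

\begin{lem}\label{lem:classical}
\begin{itemize}
\item[a)] An automorphism $s\in\Aut(\Omega/\bbK)$ fixes $K_{\mathrm{cl}}$ pointwise if and only if $s\circ\xi$ lies in the coadjoint orbit of $\xi$.
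\item[b)] An element $f\in\I_X$ is Poisson central if and only if it is algebraic over $K_{\mathrm{cl}}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $Y^\circ$ be as in Theorem \ref{theo:Rosenlicht}. Its complement is a proper closed $G$-stable subset of $Y$, so it does not contain $\Gamma$. Hence $\xi$ and $s\circ\xi$ are $\Omega$-points of $Y^\circ$. Their images in the quotient are given by the embeddings $K_{\mathrm{cl}}\subseteq\Omega$ and $s\vert_{K_{\mathrm{cl}}}$. This proves a).
\sk

For b) we work over $E$. The cotangent space of $\Gamma$ at $\xi$ is $V_E/(\fc_E+E\oone)$, and it is the space of K\"ahler differentials of $E$ over $\bbK$. Write $(-)^\perp$ for orthogonal complements in $V_E$ with respect to $\omega_\xi$. By Theorem \ref{theo:Rosenlicht} for the action of $\exp\fc$ on $\Gamma$, the differentials of the elements of $\I_X$ span the annihilator of $\fc_E\cdot\xi$, which is $\fc_E^\perp/(\fc_E+E\oone)$. The Poisson bracket is $\{f,g\}=\omega_\xi(\mathrm{d}f,\mathrm{d}g)$. So $f$ is central if and only if $\mathrm{d}f$ is represented by an element of $\fc_E^{\perp\perp}=\fc_E+\ker\omega_\xi$. Equivalently, $\mathrm{d}f$ annihilates $T_\xi\Gamma\cap(V_E\cdot\xi)$.
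\sk

This intersection is the kernel of the differential of the quotient map of $Y^\circ$, restricted to $T_\xi\Gamma$. Its annihilator is therefore spanned by the differentials of the elements of $K_{\mathrm{cl}}$. In characteristic zero, $\mathrm{d}f$ lies in this span if and only if $f$ is algebraic over $K_{\mathrm{cl}}$.
\end{proof}

\subsection{The quantum center}
Consider the $\bbK$-algebra $B:=\pi(\Q(V))\subseteq A_m(L)$. It spans $A_m(L)$ over $L$, so its center $Z(B)$ is contained in $L$. We set $K_{\mathrm{qu}}:=\Frac Z(B)\subseteq L\subseteq E$.

\begin{lem}\label{lem:quantum}
\begin{itemize}
\item[a)] An automorphism $s\in\Aut(\Omega/\bbK)$ fixes $K_{\mathrm{qu}}$ pointwise if and only if $J(s\circ\xi)=J(\xi)$.
\item[b)] If $u\in\Q(V)$ and $z=\pi(u)\in Z(B)$, then $z\in C$ and $[u]=i(z)\in Z(\D_X)$.
\item[c)] For $f\in C$, the observable $i(f)$ is central if and only if $f$ is algebraic over $K_{\mathrm{qu}}$.
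\end{itemize}
\end{lem}
\begin{proof}
The adjoint action of $V$ on $B$ is locally finite and locally nilpotent. By Engel's theorem, every non-zero ideal of $B$ contains a non-zero central element. The central localization $B':=K_{\mathrm{qu}}\,B$ is therefore simple with center $K_{\mathrm{qu}}$. Then $B'\otimes_{K_{\mathrm{qu}}}L$ is simple too, and multiplication is an isomorphism
\begin{flalign}\label{eqn:form}
B'\otimes_{K_{\mathrm{qu}}}L~\cong~A_m(L)\quad.
\end{flalign}
By Lemma \ref{lem:PBW} and Proposition \ref{prop:complete} d), we can regard $M_X$ as a $\Q(V)$-submodule of $S:=M_X\otimes_CL\cong L[q_1,\dots,q_m]$.
\sk

{\em Item a):} Let $s$ act on $\Q(V)\otimes_\bbK\Omega$ through the second factor. It maps polarizations of $\xi$ to polarizations of $s\circ\xi$, so $s(J(\xi))=J(s\circ\xi)$. By \eqref{eqn:form} and Proposition \ref{prop:complete} e), the ideal $J(\xi)$ is spanned by the kernel of $\Q(V)\otimes K_{\mathrm{qu}}\to B'$. It is thus preserved by every $s$ that fixes $K_{\mathrm{qu}}$. Conversely, suppose that $s$ preserves $J(\xi)$ and let $z=\pi(u)\in Z(B)$ with $u\in\Q(V)$. Both $u-z$ and $u-s(z)$ lie in the proper ideal $J(\xi)$, hence $s(z)=z$.
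\sk

{\em Item b):} The element $u$ acts on $S$ as the scalar $z$. Left multiplication by $u$ is therefore a module endomorphism of $M_X$, and it commutes with all module endomorphisms. So $[u]\in Z(\D_X)\subseteq i(C)$. Writing $[u]=i(z')$, we have $z\,[1]=z'\,[1]$ in $S$, and hence $z=z'$.
\sk

{\em Item c):} Suppose that $f$ is algebraic over $K_{\mathrm{qu}}$, and put $P:=i(f)$. By b) there is a polynomial $F$ with coefficients in $Z(\D_X)$ such that $F(P)=0$ and $F'(P)\neq0$. If $P$ were not central, Proposition \ref{prop:complete} c) would provide $Q\in\D_X$ with $[P,Q]\neq0$ and $[P,[P,Q]]=0$. Then $0=[F(P),Q]=F'(P)\,[P,Q]$, contradicting Lemma \ref{lem:PBW}.
\sk

Suppose now that $f$ is transcendental over $K_{\mathrm{qu}}$. Choose a derivation $\theta$ of $L$ with $\theta(K_{\mathrm{qu}})=0$ and $\theta(f)=1$. It extends to $A_m(L)$ in two ways: as $\delta:=\mathrm{id}\otimes\theta$ via \eqref{eqn:form}, and as the derivation $\tilde\theta$ that annihilates all $q_j$ and $\partial_j$. The difference is $L$-linear, so by Theorem \ref{theo:Dixmier} d) we have $\delta=\tilde\theta+\ad b$ for some $b\in A_m(L)$. Let $\theta$ act on the coefficients of $S\cong L[q_1,\dots,q_m]$ and define the operator
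\begin{flalign}
\nabla\,:=\,\theta+b\,:\,S~\longrightarrow~S\quad.
\end{flalign}
Then $[\nabla,a]=\delta(a)$ for all $a\in A_m(L)$. In particular, $\nabla$ commutes with $B$ and $[\nabla,f]=1$. Choose a non-zero $g\in C$ such that $g\,\nabla[1]\in M_X$. Since $M_X=B\,[1]$, the operator $g\nabla$ restricts to a module endomorphism of $M_X$. Its commutator with $f$ is $g\neq0$, so $i(f)$ is not central.
\end{proof}

\subsection{The main theorem}
\begin{theo}\label{theo:main}
Let $X=(V,\fc)$ be a nilpotent system over a field $\bbK$ of characteristic zero. Every $P\in Z(\D_X)$ is matched with a unique classical observable $\gamma(P)$, and this defines an isomorphism of $\bbK$-algebras
\begin{flalign}
\gamma\,:\,Z(\D_X)~\stackrel{\cong}{\longrightarrow}~Z(\I_X)\quad.
\end{flalign}
It satisfies $\gamma([\sym(c)])=c\vert_{\Gamma_X}$ for all $c\in\Sym(V)^V$. Moreover, $\D_X$ is commutative if and only if $\I_X$ is Poisson commutative, and in this case $\D_X\cong\I_X$.
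\end{theo}
\begin{proof}
By Lemmas \ref{lem:classical} a) and \ref{lem:quantum} a) and Theorem \ref{theo:Dixmier} b), we have $\Aut(\Omega/K_{\mathrm{cl}})=\Aut(\Omega/K_{\mathrm{qu}})$. Since $\Omega$ is algebraically closed of characteristic zero, every subfield $K\subseteq\Omega$ is the fixed field of $\Aut(\Omega/K)$. Hence $K_{\mathrm{cl}}=K_{\mathrm{qu}}$. Let $C^{\mathrm{alg}}\subseteq C$ be the subalgebra of elements that are algebraic over this field. Proposition \ref{prop:complete} b), together with Lemmas \ref{lem:classical} b) and \ref{lem:quantum} c), gives
\begin{flalign}
Z(\D_X)\,=\,i(C^{\mathrm{alg}})\quad,\qquad Z(\I_X)\,=\,i_0(C^{\mathrm{alg}})\quad.
\end{flalign}
So $\gamma:=i_0\circ i^{-1}$ is an isomorphism between the centers. By Proposition \ref{prop:complete} a) and Remark \ref{rem:matched}, $\gamma(P)$ is the unique observable matched with $P$. In particular, $\gamma$ does not depend on the choices made in Section \ref{sec:complete}.
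\sk

For $c\in\Sym(V)^V$, Theorem \ref{theo:Dixmier} c) and Proposition \ref{prop:complete} e) show that $\pi(\sym(c))\in Z(B)$ equals $c(\xi)=c\vert_{\Gamma}$ as an element of $E$. The formula for $\gamma([\sym(c)])$ now follows from Lemma \ref{lem:quantum} b). Finally, Proposition \ref{prop:complete} b) implies that commutativity of $\D_X$ and Poisson commutativity of $\I_X$ are both equivalent to $C^{\mathrm{alg}}=C$.
\end{proof}

By Example \ref{ex:pair}, this answers Duflo's question for all nilpotent Lie algebras. The commutativity criterion in the theorem is an algebraic form of the main result of \cite{FLMM}, which was not used in the proof. For Lie groups we obtain the following statement.

\begin{cor}\label{cor:groups}
Let $G$ be a connected and simply connected real nilpotent Lie group, $H$ a connected closed subgroup and $\varphi\in\fg^\ast$ with $\varphi([\fh,\fh])=0$. Let $\chi$ be the unitary character of $H$ with differential $\sqrt{-1}\,\varphi\vert_\fh$, and let $D_\chi(G/H)$ be the algebra of $G$-invariant differential operators on the associated line bundle.
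\begin{itemize}
\item[a)] The center of $D_\chi(G/H)$ is isomorphic to the Poisson center of $\bbC[\varphi+\fh^\perp]^H$.
\item[b)] {\em (Polynomial conjecture of Corwin and Greenleaf.)} If $\mathrm{Ind}_H^G\chi$ has finite multiplicities, then $D_\chi(G/H)\cong\bbC[\varphi+\fh^\perp]^H$.
\end{itemize}
\end{cor}
\begin{proof}
The algebra $D_\chi(G/H)$ is the algebra $\D$ in \eqref{eqn:intro} for $\fg_\bbC$, $\fh_\bbC$ and $\lambda=-\sqrt{-1}\,\varphi\vert_\fh$, see \cite{CorwinGreenleaf}. Multiplication by $\sqrt{-1}$ identifies the corresponding space $\Gamma$ with the complexification of $\varphi+\fh^\perp$. This identification is $H$-equivariant and rescales the Poisson bracket by a non-zero constant, so a) follows from Theorem \ref{theo:main}. Under the hypothesis of b), the algebra $D_\chi(G/H)$ is commutative by \cite{CorwinGreenleaf}, and the last statement of Theorem \ref{theo:main} applies.
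\end{proof}

One might hope to prove Theorem \ref{theo:main} by first lifting every classical observable to a quantum observable with the same leading term. We conclude by showing that such lifts need not exist, even for $\lambda=0$.

\begin{ex}\label{ex:anomaly}
Let $W=\bbK^3\otimes\bbK^3$ with basis $w_{jk}$, and let $\fu\subseteq\mathfrak{sl}_3\oplus\mathfrak{sl}_3$ consist of the pairs of strictly upper triangular matrices. Let $u\in\fu$ be the root vector that sends $w_{2k}$ to $w_{1k}$, and let $\epsilon\in W^\ast$ be the coefficient of $w_{33}$. On the tensor algebra $T(W)$ we let $W$ act by left multiplication and $\fu$ by derivations, and we define one further operator by
\begin{flalign}
v(a_1\cdots a_n)\,:=\,\sum_{j=1}^n\epsilon(a_j)\;a_1\cdots a_{j-1}\;u(a_{j+1}\cdots a_n)\quad,
\end{flalign}
for $a_1,\dots,a_n\in W$. It satisfies $[v,a]=\epsilon(a)\,u$ for all $a\in W$. The Lie algebra $\widehat\fh$ generated by $\fu$ and $v$ annihilates $1\in T(W)$ and satisfies $[\widehat\fh,W]\subseteq W+\widehat\fh$. It follows that the sum of $\widehat\fh$ and the free Lie algebra on $W$ is direct and forms an infinite-dimensional Lie algebra $\widehat\fg$, with $U(\widehat\fg)/U(\widehat\fg)\,\widehat\fh=T(W)$.
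\sk

Setting $\deg w_{jk}=13-2j-2k$ defines a grading in which $v$ has degree $1$ and $\fu$ lies in degrees $2$ and $4$. The quotient $\fg$ of $\widehat\fg$ by its part of degree $>20$ is thus finite-dimensional and nilpotent. Let $\fh$ be the image of $\widehat\fh$. Then $U(\fg)/U(\fg)\fh$ agrees with $T(W)$ in degrees $\leq20$.
\sk

The cubic polynomial $\det(w_{jk})$ has degree $15$ in this grading. It lies in $\I$, because it is $\fu$-invariant and $[v,W]\subseteq\fh$. Suppose that it is the leading term of some $P\in\D$. All our constructions are graded by tensor length and by the weights of the diagonal matrices, so we may assume that $P\in W^{\otimes3}$ has weight zero. Being $\fu$-invariant, $P$ is then invariant under $\mathfrak{sl}_3\oplus\mathfrak{sl}_3$, and hence it is a non-zero multiple of
\begin{flalign}
\Delta\,:=\,\sum_{\sigma,\sigma'\in\Sigma_3}\mathrm{sgn}(\sigma\sigma')\;w_{\sigma(1)\sigma'(1)}\,w_{\sigma(2)\sigma'(2)}\,w_{\sigma(3)\sigma'(3)}\quad.
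\end{flalign}
But $v(\Delta)=w_{11}w_{12}-w_{12}w_{11}\neq0$, which is a contradiction.
\end{ex}


\appendix

\section{\label{app:splitting}Technical details for Section \ref{subsec:split}}
\begin{proof}[Proof of Lemma \ref{lem:split}]
{\em Item a):} The map $a\mapsto a(q)$ is the composition of the automorphism $\exp(q\ad x)$ of $V_0[q]$ with the quotient by the central ideal $\bbK[q]\,y$. So it is a morphism of unital Lie algebras, and it satisfies $\frac{\mathrm{d}}{\mathrm{d}q}a(q)=[x,a](q)$. The universal properties of $\Q$ and $\Sy$ then yield the homomorphisms $\Phi$ and $\Phi_0$. Note that $y(q)=q$. For $a\in V_0$ consider the element
\begin{flalign}\label{eqn:inverse}
\Psi(a)\,:=\,\sum_{j\geq0}\frac{(-y)^j}{j!}\,(\ad x)^ja
\end{flalign}
of $\Q(V)$, or of $\Sy(V)$. Since $y$ commutes with $V_0$, the map $\Psi$ preserves brackets and the unit. It annihilates $y$, and its values have zero bracket with $x$ and $y$. Hence $\ovr a\mapsto\Psi(a)$, $q\mapsto y$ and $\partial\mapsto x$, respectively $r\mapsto x$, define homomorphisms in the opposite direction. Evaluating on generators shows that they are inverse to $\Phi$ and $\Phi_0$.
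\sk

{\em Item b):} Suppose first that $y\in\fc$. Then $[\fc,y]\subseteq\fc\cap\bbK\oone=0$, so $\fc\subseteq V_0$, and $\oone\notin\ovr\fc$. We have $\Phi(y)=q$, and $a(q)\equiv\ovr a$ modulo the left ideal generated by $q$. Therefore $\Phi(\Q(V)\fc)$ is the left ideal generated by $q$ and $\ovr\fc$.
\sk

Suppose next that $x\in\fc$. Then $\fc=\bbK x\oplus\fc_0$, where $\fc_0:=\fc\cap V_0$ is stable under $\ad x$. If $\oone+\mu y\in\fc$ for some $\mu\in\bbK$, then bracketing with $x$ gives $\mu\oone\in\fc$. This forces $\mu=0$ and $\oone\in\fc$, which is excluded. So again $\oone\notin\ovr\fc$. By \eqref{eqn:Taylor} and \eqref{eqn:inverse}, the sets $\Phi(\fc_0)$ and $\ovr\fc$ generate the same left ideal. Therefore $\Phi(\Q(V)\fc)$ is the left ideal generated by $\partial$ and $\ovr\fc$.
\sk

The same arguments apply to $\Phi_0$, and they give the formulas for $M_X$ and $N_X$. Invariance can be tested on any generating set of the constraint ideal. The kernel of $\ell$ on $A_1(\bbK)/A_1(\bbK)\ell$ and the kernel of $\{\ell_0,-\}$ on $\bbK[q,r]/(\ell_0)$ are both spanned by the class of $1$. This gives the formulas for $\D_X$ and $\I_X$.
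\sk

{\em Item c):} Under $\Phi_0$, the automorphisms $\exp(\mu\ad x)$ translate $q$ and fix $\Sy(\ovr V)$. By Theorem \ref{theo:Dixmier} b) we may thus assume that $\xi(y)=0$. Then $\ovr\xi$ is the form induced by $\xi\vert_{V_0}$. The plane spanned by $x$ and $y$ is non-degenerate for $\omega_\xi$, and the orthogonal complement of $y$ is $(V_0)_\Omega$. So the rank of $\omega_\xi$ exceeds that of $\omega_{\ovr\xi}$ by two, and the preimage $\fb\subseteq(V_0)_\Omega$ of a polarization $\ovr\fb$ of $\ovr\xi$ is a polarization of $\xi$. Since $y\in\fb\cap\ker\xi$, item b) gives
\begin{flalign}
M_{(V_\Omega,\,\fb\cap\ker\xi)}~\cong~\big(A_1(\Omega)/A_1(\Omega)\,q\big)\otimes M_{(\ovr V_\Omega,\,\ovr\fb\cap\ker\ovr\xi)}\quad.
\end{flalign}
The first factor is a faithful $A_1(\Omega)$-module, so the annihilator is $A_1(\Omega)\otimes J(\ovr\xi)$.
\end{proof}


\begin{thebibliography}{FLMM03}

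\bibitem[BFL21]{BFLbook}
A.~Baklouti, H.~Fujiwara and J.~Ludwig,
{\it Representation theory of solvable Lie groups and related topics},
Springer Monographs in Mathematics, Springer, Cham (2021).

\bibitem[BFL22]{BFLrestriction}
A.~Baklouti, H.~Fujiwara and J.~Ludwig,
``A proof of the polynomial conjecture for restrictions of nilpotent Lie groups representations,''
Represent.\ Theory {\bf 26}, 616 (2022).

\bibitem[BKK05]{BKK}
A.~Belov-Kanel and M.~Kontsevich,
``Automorphisms of the Weyl algebra,''
Lett.\ Math.\ Phys.\ {\bf 74}, 181 (2005).

\bibitem[BK08]{BezrukavnikovKaledin}
R.~Bezrukavnikov and D.~Kaledin,
``Fedosov quantization in positive characteristic,''
J.\ Amer.\ Math.\ Soc.\ {\bf 21}, 409 (2008).

\bibitem[BS19]{BruinsmaSchenkel}
S.~Bruinsma and A.~Schenkel,
``Algebraic field theory operads and linear quantization,''
Lett.\ Math.\ Phys.\ {\bf 109}, 2531 (2019)
[arXiv:1809.05319 [math-ph]].

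\bibitem[CT08]{CattaneoTorossian}
A.~S.~Cattaneo and C.~Torossian,
``Quantification pour les paires sym\'etriques et diagrammes de Kontsevich,''
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4) {\bf 41}, 789 (2008).

\bibitem[CG92]{CorwinGreenleaf}
L.~Corwin and F.~P.~Greenleaf,
``Commutativity of invariant differential operators on nilpotent homogeneous spaces with finite multiplicity,''
Comm.\ Pure Appl.\ Math.\ {\bf 45}, 681 (1992).

\bibitem[Dix96]{Dixmier}
J.~Dixmier,
{\it Enveloping algebras},
Graduate Studies in Mathematics {\bf 11},
American Mathematical Society, Providence, RI (1996).

\bibitem[Duf70]{Duflo70}
M.~Duflo,
``Caract\`eres des groupes et des alg\`ebres de Lie r\'esolubles,''
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4) {\bf 3}, 23 (1970).

\bibitem[Duf77]{Duflo77}
M.~Duflo,
``Op\'erateurs diff\'erentiels bi-invariants sur un groupe de Lie,''
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ (4) {\bf 10}, 265 (1977).

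\bibitem[Duf86]{Duflo86}
M.~Duflo,
contribution to: T.~Oshima (ed.),
{\it Open problems in representation theory of Lie groups},
Conference on analysis on homogeneous spaces, Katata (1986).

\bibitem[Fuj97]{Fujiwara}
H.~Fujiwara,
``Sur la conjecture de Corwin-Greenleaf,''
J.\ Lie Theory {\bf 7}, 121 (1997).

\bibitem[FLMM03]{FLMM}
H.~Fujiwara, G.~Lion, B.~Magneron and S.~Mehdi,
``A commutativity criterion for certain algebras of invariant differential operators on nilpotent homogeneous spaces,''
Math.\ Ann.\ {\bf 327}, 513 (2003).

\bibitem[Jac62]{Jacobson}
N.~Jacobson,
{\it Lie algebras},
Interscience Publishers, New York (1962).

\bibitem[Kno94]{Knop}
F.~Knop,
``A Harish-Chandra homomorphism for reductive group actions,''
Ann.\ of Math.\ (2) {\bf 140}, 253 (1994).

\bibitem[Ros56]{Rosenlicht}
M.~Rosenlicht,
``Some basic theorems on algebraic groups,''
Amer.\ J.\ Math.\ {\bf 78}, 401 (1956).

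\bibitem[Ryb04]{Rybnikov}
L.~G.~Rybnikov,
``Structure of the center of the algebra of invariant differential operators on certain Riemannian homogeneous spaces,''
Transform.\ Groups {\bf 9}, 381 (2004).

\bibitem[Sri61]{Sridharan}
R.~Sridharan,
``Filtered algebras and representations of Lie algebras,''
Trans.\ Amer.\ Math.\ Soc.\ {\bf 100}, 530 (1961).

\bibitem[Tik17]{Tikaradze}
A.~Tikaradze,
``On automorphisms of enveloping algebras,''
arXiv:1705.08035.

\bibitem[Tsu05]{Tsuchimoto}
Y.~Tsuchimoto,
``Endomorphisms of Weyl algebra and $p$-curvatures,''
Osaka J.\ Math.\ {\bf 42}, 435 (2005).

\end{thebibliography}
\end{document}
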